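\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\P{\mathbb{P}}
\def\cS{\mathcal{S}}\def\cL{\mathcal{L}}\def\cN{\mathcal{N}}\def\cP{\mathcal{P}}\def\cF{\mathcal{F}}
\def\poly{\theta^{O(1)}}\def\ii{\mathrm{i}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\algo}[3]{\bigskip\noindent\textbf{Algorithm} \texttt{#1}\par\smallskip\noindent INPUT: #2\par\noindent OUTPUT: #3}

\title{Exact polynomial optimization with a number of arithmetic operations linear in the B\'ezout number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the exact minimization of an integer polynomial on a basic closed semialgebraic set, without smoothness or genericity hypotheses. When the set of minimizers has a compact connected component, we give a probabilistic algorithm whose number of arithmetic operations is linear in the B\'ezout number of the Lagrange systems. The previous bound was cubic, and the exponent one is optimal. The bit complexity is quadratic. The same bounds hold, with no hypothesis, for deciding emptiness, for sampling connected components, and for computing the infimum on $\R^n$ or on a basic open set.
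\end{abstract}

\section{Introduction}

Exact algorithms for minimizing a polynomial under polynomial constraints, or for deciding whether the constraints have a real solution, work through critical points. A generic problem with $n$ variables, degree $d$ and $s$ active constraints has
$$D_s=\binom ns d^s(d-1)^{n-s}$$
complex critical points \cite{NR09}. The cost of the critical point method is measured as a power of this B\'ezout number, and a basic question is which power is needed.

The general algorithms in \cite{BPR06} give an unspecified constant power. Jeronimo and Perrucci \cite{JP14} obtained a cubic number of arithmetic operations for arbitrary constraints, assuming that the set of minimizers has a compact connected component. Infima were treated in \cite{Saf08,GS11} over $\R^n$, and in \cite{GS14} over algebraic sets satisfying regularity hypotheses. Bit complexity bounds for minimization and for sampling connected components are essentially cubic even on generic or smooth inputs \cite{SS18,EGS23,BGS26}. The fastest of these methods use Newton--Hensel lifting \cite{GLS01}, which expands a curve of degree $D$ to order about $D$, and so handles $D^2$ coefficients. For generic dense systems of equations, van der Hoeven and Lecerf \cite{HL21} reached the exponent $3/2$ over finite fields, and nearly quadratic bit complexity over $\Q$.

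Numerical continuation can follow a path in polynomial time on average \cite{BC11}, but its cost depends on condition numbers. Singular endpoints are computed by endgames (see \cite{MSW91} and, recently, \cite{CHW26,KKZ26}). These apply in a neighborhood of the endpoint that may be doubly exponentially small.

Here we show that, for integer input, polynomially many arithmetic operations per critical point suffice in the worst case. Let $d\ge2$ be even. Let $f_1,\dots,f_m,g\in\Z[x_1,\dots,x_n]$ be given by a division-free straight-line program of length $L\ge m$, whose intermediate results have degree at most $d$ and coefficients with absolute sum at most $2^h$. Dense and sparse encodings give such programs. Put
$$E=\{x\in\R^n\mid f_1(x)=\dots=f_l(x)=0,\ f_{l+1}(x)\ge0,\dots,f_m(x)\ge0\}.$$
As in \cite{JP14}, let
$$D=\max_{s\le\min\{n,m\}}D_s,\qquad \Upsilon=\sum_{s_1+s_2\le n}\binom l{s_1}\binom{m-l}{s_2}2^{s_1},$$
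so that $\Upsilon$ counts the possible active sets. For a requested number $b\ge1$ of correct bits, let
$$\theta=n+d+h+\lceil\log(m+1)\rceil+\lceil\log b\rceil .$$
Our main result is as follows.

\begin{theorem}\label{main}
Suppose that $g$ attains a minimum $g_{\min}$ on $E$, and that the set $E^{\min}$ of minimizers has a compact connected component. With probability at least $1-2^{-\theta}$, Algorithm \emph{\texttt{Minimize}} (Section~\ref{sec:alg}) approximates within $2^{-b}$ the value $g_{\min}$ and the points of a finite subset of $E^{\min}$ that meets every compact connected component of $E^{\min}$. It performs
$$\Upsilon\,D\,L\,\poly$$
arithmetic operations and comparisons in $\Q$. When run with rounding, it performs
$$\Upsilon\,D\,(D+b)\,L\,\poly$$
bit operations. Within this second bound it also describes $g_{\min}$, and each coordinate of one minimizer, by an integer polynomial and an isolating interval.
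\end{theorem}

The points being approximated are true minimizers: reality, feasibility and ties between critical values are decided exactly. The exponent of $D$ in the first bound cannot be lowered. Indeed, if $T_d$ is the Chebyshev polynomial, then $\sum_jT_d(x_j)$ has $(d/2)^n$ isolated minimizers on $\R^n$, while $\Upsilon=1$, $D=(d-1)^n$, and $d$ may be any large constant.

Several related problems need no hypothesis.

\begin{theorem}\label{second}
The following tasks can be performed with the same probability and within the same two bounds.
\begin{enumerate}
\item[(a)] Decide whether $E$ is empty, and approximate within $2^{-b}$ a point in each of its connected components.
\item[(b)] Decide whether the infimum of $g$ on $\mathcal O=\{f_1>0,\dots,f_m>0\}$ is $+\infty$, $-\infty$ or finite, and in the last case approximate it within $2^{-b}$. For $m=0$, also decide whether it is attained and, if so, approximate a minimizer. Here $D$ and $\Upsilon$ are those of $m+1$ inequalities.
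\end{enumerate}
\end{theorem}

Thus global optimization on $\R^n$ takes $(d-1)^nL\poly$ arithmetic operations. By summing squares, real solvability of any system of equations of degree at most $d$, even or odd, takes $(2d-1)^nL\poly$ operations. For quadratic equations this is $3^n$ times a polynomial in the input size.

We point out the limits of these statements. Our bounds depend polynomially on $h$, whereas the bound in \cite{JP14} holds for arbitrary real coefficients. The exact algebraic description is obtained within the quadratic bit bound, not within the linear arithmetic one. The compactness hypothesis of \cite{JP14} is kept in Theorem~\ref{main}.

We use a randomized form of the deformation of \cite{JPS10,JP14}, and continue all its solutions towards $t=0$ in the coordinate $\log t$. The singularities of the solutions are so sparse that the sum of the numbers $\log(1/|t|)$ at which they occur is only $D\poly$. A monodromy cycle far from all singularities passes from $|t|$ to $|t|^2$ at polynomial cost per solution. The other solutions are moved by Taylor expansions of order about $\log(1/|t|)$. Each expansion serves all the solutions that it reaches by winding around $t=0$. This sharing allows us to charge only polynomially many expansions to each singularity.

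The step on cycles is a certified relative of the Cauchy endgame \cite{MSW91}, and continuation by long Taylor expansions is classical (see \cite{vdH99}). Bounding heights for this deformation through resultants follows \cite{JPT13}. Amortization by the Mahler measure is familiar from root isolation \cite{EMT10,KS15}. The new ingredients are the sharing and charging argument (Lemma~\ref{punct} and Proposition~\ref{transport}) and the size estimate that makes it effective (Lemma~\ref{growth}).

Section~\ref{sec:not} collects preliminaries. Section~\ref{sec:def} defines the deformation and relates it to the minimizers. Section~\ref{sec:curve} contains the estimates for its solution curve. The algorithms and the proofs of the theorems are in Section~\ref{sec:alg}.

\section{Notation and preliminaries}\label{sec:not}

Logarithms are in base $2$, and $\log^+=\max\{\log,0\}$. Vectors carry the maximum norm. The norm of a polynomial is the sum of the absolute values of its coefficients. All implied constants are absolute and effective, and we enlarge $\theta$, if necessary, beyond a suitable absolute constant. An event holds \emph{with high probability} if it fails with probability at most $2^{-2\theta}$. Note that $D$ and $(2m+1)^n$ are $2^{O(\theta^2)}$.

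\subsection{Algorithms and complexity}

In the arithmetic model, the four operations and comparisons in $\Q$ have unit cost, and random bits are available. There is no floor function. Complex numbers are handled as pairs. In the bit model we run the same procedures, rounding to the precisions indicated. A straight-line program is always evaluated exactly on its rounded inputs. An algorithm that exceeds its time bound because of an unlucky random choice is stopped.

We use the following facts, where $\tilde O$ hides logarithmic factors. Polynomial multiplication, discrete Fourier transforms of any length, and multipoint evaluation, all in size $k$, take $\tilde O(k)$ arithmetic operations \cite{GG13}. On $p$-bit data the first two take $\tilde O(kp)$ bit operations. Exact evaluation at $k$ points with $\poly$-bit rational coordinates and a common denominator takes $\tilde O(k(k+p))\poly$ bit operations. The number $\pi$, and exponentials of arguments of modulus $O(p)$, can be computed to $p$ bits with $(\log p)^{O(1)}$ arithmetic operations, or $\tilde O(p)$ bit operations \cite{Bre76}.

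\subsection{Roots of integer polynomials}

Let $0\ne A\in\Z[U]$ have degree at most $N$ and coefficients bounded by $2^H$. Its Mahler measure satisfies $\mathsf M(A)\le(N+1)2^H$. Its nonzero roots satisfy
\begin{equation}\label{mahler}
|\alpha|\ge2^{-H-1},\qquad \sum_{\alpha\ne0}\log^+(1/|\alpha|)\le\log\mathsf M(A).
\end{equation}
Sums and products over roots count multiplicities. Let $\operatorname{sep}(\alpha)$ be the distance from $\alpha$ to the nearest different root. The next bound is known (see \cite{KS15}); we include its short proof.

\begin{lemma}\label{sep}
$\sum_\alpha\log^+(1/\operatorname{sep}(\alpha))\le N^2+2N\log\mathsf M(A)$.
\end{lemma}

\begin{proof}
Let $A_1\in\Z[U]$ be the primitive squarefree part of $A$, of degree $N_1\geq1$. Factoring $A_1$ gives
$$|A_1'(\alpha)|\le\min\{1,\operatorname{sep}(\alpha)\}\,2^N\,\mathsf M(A)\max\{1,|\alpha|\}^{N_1-1}.$$
Multiply over the roots of $A$, and use that $\operatorname{Res}(A,A_1')$ is a nonzero integer.
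\end{proof}

\subsection{Functions of bounded valence}

\begin{lemma}\label{val}
Let $\psi$ be holomorphic and without zeros on a disc of radius $r$. If $\psi$ is constant or takes each value at most $N$ times, then $|\psi'|\le250N|\psi|/r$ at the center.
\end{lemma}

\begin{proof}
By Bloch's theorem \cite[Chapter XII]{Con78}, the image of a branch of $\ln\psi$ contains discs of any radius less than $r|\psi'/\psi|/72$. A disc of radius greater than $\pi N$ contains $N+1$ points congruent modulo $2\pi\ii$.
\end{proof}

\section{The deformation}\label{sec:def}

\subsection{Defining the deformation}

Let $\varphi=T_d+2$. Then $\varphi(x)\ge\max\{1,|x|\}$ on $\R$, and $|\varphi(x)|\ge|x|^d/4$ for complex $|x|\ge3$. The roots of $\varphi'$ are simple, and the critical values of $\varphi$ lie in $\{1,3\}$. We introduce:
\begin{itemize}
\item independent uniform parameters $a_{ij},\beta_j\in\{1,\dots,2^{\theta^4}\}$, and $\Lambda=2^{\theta^{c_0}}$, where $c_0\ge5$ is an absolute constant fixed in Lemma~\ref{start};
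\item the polynomials
$$\tilde f_i=\Lambda\Big(a_{i0}+\sum_{j=1}^na_{ij}\varphi(x_j)\Big),\qquad \tilde g=\sum_{j=1}^n\big(\Lambda a_{0j}\varphi(x_j)+\beta_jx_j\big),$$
which satisfy $\tilde f_i\ge1+\|x\|$ and $\tilde g\ge\|x\|$ on $\R^n$;
\item for $S\subset\{1,\dots,m\}$ with $s=|S|\le n$ and $\sigma\in\{\pm1\}^S$, the Lagrangian
$$\cL=g+t\tilde g-\sum_{i\in S}\lambda_i(\sigma_if_i+t\tilde f_i),$$
with gradient $\nabla\cL$ and Hessian $J$ taken in $v=(x,\lambda)$;
\item with $z=(x,\lambda,u)$, the system and the curve
$$\Phi(t,z)=(\nabla\cL,\ u\det J-1),\qquad X_{S,\sigma}=\{(t,z)\mid\Phi(t,z)=0\};$$
\item the set $\cS$ of pairs $(S,\sigma)$ with $\sigma_i=1$ for $i>l$, which has $\Upsilon$ elements.
\end{itemize}
The curve $X_{S,\sigma}$ is smooth, and $t$ is a local coordinate at each of its points. We homogenize $\nabla\cL=0$ in $\P^n\times\P^s$ as $s$ equations of bidegree $(d,0)$ and $n$ equations of bidegree $(d-1,1)$. Its B\'ezout number is then $D_s$.

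\subsection{Geometric properties}

\begin{lemma}\label{start}
With high probability, the following hold for all $(S,\sigma)$.
\begin{enumerate}
\item[(a)] For all but finitely many $t$, the homogenized system has exactly $D_s$ solutions. They are affine and satisfy $\det J\ne0$.
\item[(b)] For $e^{-16\pi}\le|t|\le1$, the fiber of $X_{S,\sigma}$ has $D_s$ points, which can be computed to $p$ bits with $DL(\theta p)^{O(1)}$ bit operations.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Schwartz--Zippel lemma we may assume two conditions. First, all minors of $(a_{ij})_{i\ge0,\,j\ge1}$ are nonzero. Second, for every $T\subset\{1,\dots,n\}$ with $|T|=s$, if the $Y_j$ with $j\notin T$ lie in $\{1,3\}$, then the solution of $a_{i0}+\sum_ja_{ij}Y_j=0$ $(i\in S)$ has $Y_j\notin\{1,3\}$ for all $j\in T$. These are $2^{O(\theta^2)}$ inequations of degree at most $n+1$.

Let $\cL^0$ be the coefficient of $t\Lambda$ in $\cL$, and put $\mu_j=a_{0j}-\sum_{i\in S}\lambda_ia_{ij}$. The equations $\nabla\cL^0=0$ are
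$$a_{i0}+\sum_ja_{ij}\varphi(x_j)=0\quad(i\in S),\qquad \varphi'(x_j)\mu_j=0\quad(1\le j\le n).$$
Choose $T$, and a root $x_j$ of $\varphi'$ for each $j\notin T$. The first equations determine $\varphi(x_j)$ for $j\in T$, leaving $d$ choices for each such $x_j$. The equations $\mu_j=0$ $(j\in T)$ determine $\lambda$. This gives $D_s$ distinct solutions. At each of them the Hessian determinant is
$$\pm\det(a_{ij})_{i\in S,j\in T}^2\prod_{j\in T}\varphi'(x_j)^2\prod_{j\notin T}\varphi''(x_j)\mu_j .$$
Every factor is a nonzero algebraic number of degree at most $d$ and logarithmic height $\poly$. Hence the solutions and the inverse Hessians are bounded by $2^{\poly}$, independently of $\Lambda$. Each solution is approximated in polynomial time by univariate root finding.

For the values of $t$ in (b), the norm of $\cL/(t\Lambda)-\cL^0$ is at most $2^{\theta^5}/\Lambda$. For $c_0$ large, Kantorovich's theorem shows that Newton's method, started at these solutions, converges quadratically to $D_s$ distinct regular solutions of $\nabla\cL=0$. No fiber has more than $D_s$ points, so (b) follows.

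For (a), it remains to exclude solutions at infinity for one value of $t\in\P^1$, since their absence is an open condition. Take $t=\infty$. The terms with $\beta_j$ vanish when $x_0\lambda_0=0$. If $x_0=0$, the equations $\sum_ja_{ij}x_j^d=0$ force at least $s+1$ of the $x_j$ to be nonzero. The corresponding homogenized $\mu_j$ then vanish, which forces $(\lambda_0,\lambda)=0$. If $x_0=1$ and $\lambda_0=0$, at most $s-1$ of the homogenized $\mu_j$ vanish. Then at least $n-s+1$ of the values $\varphi(x_j)$ lie in $\{1,3\}$, contrary to the second condition.
\end{proof}

Near $t=0$, the $D_s$ solutions are Puiseux series. A \emph{real branch} is one of them that is real for small $t>0$.

\begin{proposition}\label{limit}
\begin{enumerate}
\item[(a)] Let $\mathcal U\subset\R^n$ be compact. Suppose that the set $C$ of minimizers of $g$ on $E\cap\mathcal U$ is nonempty and lies in the interior of $\mathcal U$. Then, for some $(S,\sigma)\in\cS$, there is a real branch of $X_{S,\sigma}$ on which $x(t)$ tends to a point of $C$.
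\item[(b)] Suppose that one $f_i$ is the constant $1$ and that $\mathcal O\ne\emptyset$. Then, for $\sigma=(-1,\dots,-1)$ and some $S$, there is a real branch on which $f_i(x(t))\ge t$ for all $i$ and all small $t$, and $g(x(t))\to\inf_{\mathcal O}g$. If this infimum is attained, $x(t)$ is bounded.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For $t>0$, let $E_t\supset E$ be defined by $f_i+t\tilde f_i\ge0$ for all $i$, and $-f_i+t\tilde f_i\ge0$ for $i\le l$. Let $x_t$ minimize $g+t\tilde g$ on $E_t\cap\mathcal U$. Comparison with a point of $C$ shows that all limit points of $x_t$ lie in $C$. So $x_t$ is a local minimizer on $E_t$ for small $t$.

Two constraints with the same index cannot both be active, because $\tilde f_i>0$. If fewer than $n$ constraints are active at $x_t$, take all of them, and otherwise take any $n$. Their gradients and that of $g+t\tilde g$ are linearly dependent, by Lagrange's theorem in the first case and by counting in the second. By Lemma~\ref{start}(a), $x_t$ comes from a real point of some $X_{S,\sigma}$. Along a sequence $t\to0$, the pair $(S,\sigma)$ and the branch are fixed and $x_t$ converges. A Puiseux series that converges along a sequence has that limit.

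(b) The sets $\{f_i\ge t\tilde f_i\ \forall i\}$ are compact and increase to $\mathcal O$ as $t\to0$. Let $x_t$ minimize $g+t\tilde g$ on them. For any $x'\in\mathcal O$ and small $t$,
$$\inf\nolimits_{\mathcal O}g+t\|x_t\|\le g(x_t)+t\tilde g(x_t)\le g(x')+t\tilde g(x').$$
Thus $g(x_t)\to\inf_{\mathcal O}g$, and $x_t$ is bounded if some $x'$ is a minimizer. Conclude as in (a), noting that a real Puiseux series has constant sign for small $t>0$.
\end{proof}

\section{The solution curve}\label{sec:curve}

Fix $(S,\sigma)$ and write $X=X_{S,\sigma}$. Let $\cF$ be the family consisting of the coordinates of $z$ and the functions $g$, $g\pm1$, $f_i$, $f_i-t$.

\subsection{Heights}

\begin{lemma}\label{height}
There is $H=D\poly$, independent of $(S,\sigma)$ and with $H\ge2D$, such that for each $\psi\in\cF$ there is a nonzero polynomial
$$A_\psi(t,U)=a_\psi(t)\prod_{P\in X,\ t(P)=t}(U-\psi(P))\in\Z[t,U]$$
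with degree at most $H$ in $t$ and coefficients bounded by $2^H$. The equality holds for generic $t$.
\end{lemma}

\begin{proof}
Let $\psi\ne u$, or $\psi=\det J$, and homogenize $\psi$ in bidegree $(\delta,\delta)$, with $\delta=2nd$. Let $A_\psi$ be the resultant on $\P^n\times\P^s$ of the equations $\nabla\cL=0$ and the form $Ux_0^\delta\lambda_0^\delta-\psi$. The supports are essential and span the full lattice. So the degree of the resultant in each form is the B\'ezout number of the other forms. This is $D_s$ for the last form, and at most $(n+1)\delta D_s$ for the others.

For generic $t$, Lemma~\ref{start}(a) shows that the resultant, as a polynomial of degree $D_s$ in the last form, vanishes exactly on $D_s$ distinct hyperplanes. This gives the product formula. By \cite[Lemma 1.3]{Som04}, the absolute value of a resultant is at most the product of the norms of the forms, each raised to the corresponding degree. Apply this for $|t|=|U|=1$ and use Cauchy's inequalities. For $\psi=u$, reverse $A_{\det J}$ as a polynomial in $U$.
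\end{proof}

Let $\bar X$ be the smooth compactification of $X$. A point $\gamma$ of $\bar X$ over $t=0$, with ramification index $c_\gamma$, corresponds to a cycle of $c_\gamma$ Puiseux series. Lemma~\ref{height} and \eqref{mahler} have three consequences for $\psi\in\cF$.
\begin{itemize}
\item[(H1)] If $\psi$ is not identically zero near $\gamma$, the leading coefficient of its Puiseux series has modulus at least $2^{-H-1}$. Indeed, it is a nonzero root of an edge polynomial of the Newton polygon of $A_\psi$.
\item[(H2)] Divide $A_\psi$ by the largest possible power of $t$ and set $t=0$. The result $A^0_\psi\in\Z[U]$ is a nonzero multiple of $\prod(U-\psi(\gamma))^{c_\gamma}$, the product being over the $\gamma$ where $\psi$ has no pole.
\item[(H3)] On each branch, $\psi$ is identically zero or has no zero with $0<|t|<2^{-H-1}$. Indeed, such a zero is a root of the lowest nonzero coefficient of $A_\psi$ with respect to $U$.
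\end{itemize}

\subsection{Punctures}

Write $t=e^{2\pi\ii w}$, and call $\operatorname{Im}w$ the \emph{depth}. A \emph{puncture} is a point $Q\in\bar X\setminus X$ with $t(Q)\ne0,\infty$. Denote its depth by $y_Q$, and the ramification index of $t$ at $Q$ by $e_Q$. Away from the images of the punctures, $X$ is a covering of degree $D_s$ of $\C^*$.

\begin{lemma}\label{punct}
Every puncture has $y_Q<H$, and
$$\sum_Qe_Q\,(1+\max\{y_Q,0\})\le D\poly .$$
\end{lemma}

\begin{proof}
Let $p_Q\ge1$ be the largest pole order at $Q$ of a coordinate of $z$. By Gauss's lemma, the multiplicity of a number $\tau$ as a root of $a_\psi$ is at least the sum of the pole orders of $\psi$ at the points over $t=\tau$. Apply \eqref{mahler} to $a_\psi$ for each coordinate $\psi$. This gives $y_Q<H$, and the claimed inequality with $p_Q$ in place of $e_Q$. It remains to show that $e_Q\le p_Q\poly$.

Choose a local parameter $\tau$ with $t=t(Q)+\tau^{e_Q}$. Write
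$$\nabla\cL(t,v)-\nabla\cL(t,v')=\mathcal B(t,v,v')(v-v'),$$
where $\mathcal B$ is a polynomial matrix with $\mathcal B(t,v,v)=J$, and $\det\mathcal B$ has degree at most $\delta=2nd$ in $(v,v')$. The function
$$(\tau\tau')^{\delta p_Q}\det\mathcal B\big(t(\tau),v(\tau),v(\tau')\big)$$
is holomorphic near the origin. It vanishes on the lines $\tau'=\zeta\tau$ with $\zeta^{e_Q}=1$, $\zeta\ne1$, since $v(\tau)$ and $v(\zeta\tau)$ are different solutions for the same $t$. So its order is at least $e_Q-1$. On the diagonal it equals $\tau^{2\delta p_Q}/u(\tau)$, which has order at most $(2\delta+1)p_Q$.
\end{proof}

A point $P\in X$ over $w$ determines a germ $z(w)$. We write $P+a$ for its continuation along the segment $[w,w+a]$, when it exists. For $a\in\Z$ this is a point of the same fiber. The \emph{free radius} $r(P)\in(0,\infty]$ is the radius of the largest disc centered at $w$ to which the germ extends holomorphically. It is $1$-Lipschitz along paths of continuation. If it is finite, the extension tends to a puncture at some boundary point of that disc. The straight rays leaving a puncture $Q$ are parametrized by an angle in $\R/2\pi e_Q\Z$.

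The point $P$ lies on a \emph{cycle} of length $c$ if $P+a$ exists for all real $a$, and $c$ is the least positive integer with $P+c=P$. The germ then extends periodically to a maximal open horizontal strip, which we call the \emph{strip} of the cycle. On each boundary line of the strip, the extension tends to a puncture at some point.

Put $\rho=2^{-\theta^3}$. Choose $\xi\in[0,1)$ and $\eta\in[4,8)$ uniformly among the multiples of $\rho$. The \emph{guide lines} are $\operatorname{Re}w=\xi$, and $\operatorname{Im}w=2^j\eta$ for $0\le j\le\theta^3$. All the curves $X_{S,\sigma}$ together have $2^{O(\theta^2)}$ punctures. Hence, with high probability,
\begin{equation}\label{guide}
r(P)\ge10\rho\quad\text{for every point $P$ over a guide line.}
\end{equation}

\subsection{The size of the solutions}

The height bound alone would allow $\log\|z\|$ to be exponentially large at small depth. The next lemma rules this out.

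\begin{lemma}\label{growth}
There is $K=\poly$ such that, with high probability, for all $(S,\sigma)$, every point $P$ with $r(P)\ge\rho$ and depth $y\in[1,2^{\theta^3}]$ satisfies $\log\|z(P)\|\le Ky$.
\end{lemma}

\begin{proof}
\textsc{Step 1.} Fix $t$ with $0<|t|\le1$, one of the random parameters $a$, and the values of the others. As $a$ varies in $\C$, the equations $\Phi=0$ define a smooth curve, possibly empty, with $a$ as a local coordinate. Let $\psi$ be a coordinate of $v$, or the critical value $V=\cL(t,v)$. By B\'ezout's inequality there is $N=2^{O(\theta^2)}$ with the following properties. The curve has at most $N$ places at infinity, and $\psi$ takes each value at most $N$ times on the components where it is not constant.

Suppose that $a$ is at distance at least $250N$ from the projections of these places and of the isolated zeros of $\psi$. By Lemma~\ref{val},
\begin{equation}\label{logder}
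|\partial\psi/\partial a|\le|\psi|
\end{equation}
at all points over $a$. This excludes only $O(N^2)$ integers. So, for a given $t$, \eqref{logder} holds for all $a$, $\psi$ and $(S,\sigma)$, except with probability $2^{O(\theta^2)-\theta^4}$.

\smallskip\textsc{Step 2.} Assume \eqref{logder} at a point over $t$. Let $\lambda^*=\max\{1,\|\lambda\|\}$, and let $\Gamma=2^{\poly}$ be sufficiently large. Since $\nabla\cL=0$,
$$\frac{\partial V}{\partial a_{0j}}=t\Lambda\varphi(x_j),\qquad \frac{\partial V}{\partial a_{ij}}=-t\Lambda\lambda_i\varphi(x_j),\qquad \frac{\partial V}{\partial a_{i0}}=-t\Lambda\lambda_i .$$
Moreover, $d\cdot V$ is the value of $d\cdot\cL-x\cdot\nabla_x\cL$. This polynomial is affine in $\lambda$ and, by Euler's identity, has degree at most $d-1$ in $x$. If $\|x\|\ge3$, we get
$$|t|\,\lambda^*\|x\|^d/4\le|V|\le\Gamma\lambda^*\|x\|^{d-1}.$$
Hence $\|x\|\le4\Gamma/|t|$. Since $V=g+t\tilde g$ at a solution, we also get $|\lambda_i|\le|V|/|t|\le\Gamma\max\{1,\|x\|\}^d/|t|$.

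Now differentiate $\nabla\cL=0$ with respect to $\beta_j$ and $a_{i0}$. This shows that the columns of $J^{-1}$ are $-t^{-1}\partial v/\partial\beta_j$ and $(t\Lambda)^{-1}\partial v/\partial a_{i0}$. By \eqref{logder}, their entries are at most $\|v\|/|t|$. As $u=\det J^{-1}$, we conclude that
\begin{equation}\label{size}
\log\|z\|\le\poly\,(1+\log(1/|t|)).
\end{equation}

\textsc{Step 3.} Enlarge $N$ so that it also bounds the valence of the nonconstant coordinates on the components of $X$. Take the square grid of mesh $\rho/(10^4N^2)$ in $\C/\Z$, at depths from $1/2$ to $2^{\theta^3+1}$. It has $2^{O(\theta^3)}$ points. With high probability, \eqref{size} holds over all of them.

Let $r(P)\ge\rho$, and let $\psi$ be a coordinate of the germ on the disc of radius $\rho$. If $\psi$ is constant, evaluate it at a grid point. Otherwise it has at most $N$ zeros in the disc. So some concentric circle, of radius between $\rho/4$ and $\rho/2$, stays at distance $\rho_1=\rho/(10N)$ from them. Within distance $\rho_1/2$ of this circle, Lemma~\ref{val} gives $|\psi'/\psi|\le500N/\rho_1$. Therefore, at each point of the circle, $|\psi|$ is at most twice its value at the nearest grid point. The maximum principle completes the proof.
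\end{proof}

From now on we assume that Lemmas~\ref{start} and~\ref{growth} and condition \eqref{guide} hold.

\subsection{Newton's operator}

Let
$$\Psi=\begin{pmatrix}u\operatorname{adj}J&0\\-u^3(\nabla\det J)^{\mathsf T}\operatorname{adj}J&u\end{pmatrix},\qquad \cN(z)=z-\Psi(t,z)\Phi(t,z).$$
A direct multiplication shows that $(\partial_z\Phi)\Psi-I$ is a multiple of $u\det J-1$. Forward differentiation and division-free determinant algorithms give programs of length $L\poly$ for $\Phi$ and $\cN$. Their intermediate results have degree $\poly$ and norm $2^{\poly}$.

For $y=2^j\eta\le2^{\theta^3-2}$, put
$$M=(D+2)2^{4Ky},\qquad B=2^{\kappa y}.$$
Here $\kappa=\poly$ is a sufficiently large power of two, independent of $y$; in particular $B\ge100\kappa DM$. Points with free radius at least $\rho$ and depth in $[y/2,4y]$ have $\|z\|\le M/(D+2)$.

\begin{lemma}\label{newton}
In any commutative complex Banach algebra with unit, the following hold for $\|t\|\le2$ and $\|z\|\le4M$.
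\begin{enumerate}
\item[(a)] The maps $\Phi$, $\cN$ and the members of $\cF$ are bounded by $B$, and are $B$-Lipschitz in $(t,z)$.
\item[(b)] If $\Phi(t,z^*)=0$ and $\|z^*\|\le4M$, then $\|\cN(z)-z^*\|\le B\|z-z^*\|^2$. In particular, two such zeros are at distance at least $1/B$.
\item[(c)] If $\|z\|\le3M$ and $\|\Phi(t,z)\|\le B^{-4}$, there is a zero within $2B\|\Phi(t,z)\|$ of $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the degree and norm bounds. Part (b) follows from Taylor's formula, since $\Psi$ inverts $\partial_z\Phi$ at $z^*$. Taylor's formula also expresses $\Phi(t,\cN(z))$ as a quadratic form in $\Phi(t,z)$, with polynomial coefficients obeying bounds of the same kind. Thus $\|\Phi(t,\cN(z))\|\le B\|\Phi(t,z)\|^2$ and $\|\cN(z)-z\|\le B\|\Phi(t,z)\|$. Iterating gives (c).
\end{proof}

\section{The algorithm}\label{sec:alg}

The computation proceeds in rounds $y=\eta,2\eta,4\eta,\dots$. Round $y$ moves the whole fiber from $w_y=\xi+\ii y$ to $w_{2y}$. A point is \emph{known} if we have an approximation within $B^{-2}$. By Lemma~\ref{newton}(b), it can then be refined to error $B^{-p}$ in $O(\log p)$ steps. A cycle of length $c$ through a point $P$ over $w_y$ is known if the points $P+j/q$ $(0\le j<qc)$ are known, where $q=8\kappa$.

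In round $y$, a procedure has \emph{cost} $C$ if it uses $CL\poly$ arithmetic operations and, with rounding, $CyL\poly$ bit operations. Norms are only estimated; the thresholds below leave room for this. We put
$$R=y/64,\qquad W_y=\sum_{y/4\le y_Q\le8y}e_Q .$$
A cycle is \emph{clear} if its strip contains all depths in $(y/4,8y)$.

Our first subroutine moves a clear cycle through a whole round. On a cycle of length $c$, the germ is a Laurent series $Z=\sum z_j\omega^j$ in $\omega=e^{2\pi\ii(w-w_y)/c}$. We use the Banach algebra norm
$$\|Z\|=\sum_j\|z_j\|\max\{1,e^{-2\pi yj/c}\},$$
taken coordinatewise, which dominates the values at depths in $[y,2y]$.

\algo{Annulus}{A known cycle of length $c$ through a point $P$ over $w_y$.}{Failure, or a Laurent polynomial $\tilde Z$ and the known cycle over $w_{2y}$.}
\begin{enumerate}
\item Refine the $qc$ samples to error $B^{-30}$. By a discrete Fourier transform, compute the coefficients of $\tilde Z$ with indices $|j|\le2\kappa c$.
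\item Fail unless $\|\tilde Z\|\le2M$, $\|\Phi(t,\tilde Z)\|\le B^{-5}$, and the value of $\tilde Z$ at $w_y$ is within $2B^{-2}$ of $P$.
\item Evaluate $\tilde Z$ at the points $w_{2y}+j/q$ by another transform.
\end{enumerate}

\begin{proposition}\label{annulus}
\emph{\texttt{Annulus}} has cost $c$. If it succeeds, the cycle continues to depth $2y$ and $\|\tilde Z-Z\|\le2B^{-3}$. It succeeds on every clear cycle.
\end{proposition}

\begin{proof}
We have $t=t(w_y)\omega^c$. All Laurent polynomials involved have $c\poly$ terms, and $y\poly$ bits of precision suffice. This gives the cost. If Step 2 is passed, Lemma~\ref{newton}(c) gives an exact solution in the Banach algebra within $2B^{-3}$ of $\tilde Z$. By Lemma~\ref{newton}(b), its value at $w_y$ is $P$, so it is the continuation of $P$.

Let the cycle be clear, and put $k=2\kappa$, so that $q=4k$ and $e^{-\pi ky}\le B^{-9}$. Cauchy's inequalities at depths $y/2$ and $4y$ bound the weighted $j$-th coefficient of $Z$ by $Me^{-\pi y|j|/c}/(D+2)$. Hence $\|Z\|\le M$, and the terms with $|j|>kc$ have norm at most $MB^{-9}$. In the transform, a coefficient with $|j|\le kc$ is aliased only with coefficients whose indices have modulus at least $3kc$. These add up to at most $Me^{-3\pi ky}$, and the weight of the index $j$ is at most $e^{2\pi ky}$. Including the sample errors, we obtain
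$$\|\tilde Z-Z\|\le(2kc+2)MB^{-9}+B^{-10}\le B^{-8}.$$
So Step 2 is passed.
\end{proof}

The second subroutine certifies a disc of continuation. For a power series $\sum a_j\zeta^j$, write $\|\cdot\|_\varrho$ for the norm $\sum|a_j|\varrho^j$.

\algo{Disc}{A known point $P$ over $w$, at depth in $[y,2y]$, and a radius $r\in[\rho,R]$.}{Failure, or a polynomial approximating $Z(\zeta)=z(w+r\zeta)$.}
\begin{enumerate}
\item Let $\nu$ be the least power of two with $\nu\ge6\log B$. Refine $P$ to error $B^{-2\log\nu-7}$.
\item For $i=1,\dots,\log\nu$, apply $\cN$ modulo $\zeta^{2^i}$. Fail as soon as an iterate has $\|\cdot\|_2>2M$. Otherwise return the last iterate.
\end{enumerate}

\begin{proposition}\label{disc}
\emph{\texttt{Disc}} has cost $y$. If it succeeds, then $r(P)\ge r$, and the output is within $B^{-3}$ of $Z$ for $|\zeta|\le1$. It succeeds if $r(P)\ge5r$.
\end{proposition}

\begin{proof}
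We have $\|t\|_2\le1$, since $2r\le y$. With exact data, the iterates are the truncations of $Z$. Until a failure occurs, Lemma~\ref{newton}(a), applied in the truncated algebras, shows that each step multiplies the error by at most $2B$, including rounding. So all errors are at most $B^{-6}$, with a working precision of $y\poly$ bits. As $\nu\le y\poly$, the cost follows.

On success, the exact truncation $Z_\nu$ has $\|Z_\nu\|_2\le3M$. Its residual $\Phi(t,Z_\nu)$ is divisible by $\zeta^\nu$ and has $\|\cdot\|_2\le B$, hence $\|\cdot\|_1\le B^{-5}$. Lemma~\ref{newton}(c) gives a solution on the closed unit disc within $2B^{-4}$ of $Z_\nu$. By Lemma~\ref{newton}(b), it takes the value $P$ at $0$.

If $r(P)\ge5r$, then $\|Z(\zeta)\|\le M/3$ for $|\zeta|\le4$. Thus $\|Z\|_2\le M$, and no failure occurs.
\end{proof}

We need to locate known points in a set $\cP$ of known points of one fiber. Sort $\cP$ by the first real coordinate, cut at gaps larger than $4B^{-2}$, and repeat in each class with the next real coordinate. The final classes have diameter less than $1/B$, so they are singletons by Lemma~\ref{newton}(b). The resulting search tree has cost $|\cP|$, and each query has cost $1$.

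The third subroutine moves many points at once.

\algo{Transport}{A segment $[w,w']$ of a guide line, of length $\ell$, at depths in $[y,2y]$, with $\ell\le1$ if it is horizontal. A set $\cP$ of known points over $w$.}{The known point $P+(w'-w)$ for each $P\in\cP$.}
\begin{enumerate}
\item Build the search tree of $\cP$. While $\cP$ has an unmarked point $P$, choose one, call it a \emph{pivot}, and do the following.
\begin{enumerate}
\item Find the largest $r\in\{R,R/2,R/4,\dots\}$, with $r\ge\rho$, for which \texttt{Disc} succeeds at $P$.
\item By multipoint evaluation, compute the points $P+j$ for $j\in\Z$, $|j|\le r/2$. Mark those that are unmarked points of $\cP$.
\item If $r\ge2\ell$, obtain the continuations of the newly marked points by evaluating the same polynomial at the points corresponding to $w'+j$. Otherwise, put these points in a set $\cP'$.
\end{enumerate}
\item If $\cP'\ne\emptyset$, transport it recursively along the first half of the segment, and then along the second half.
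\end{enumerate}

\begin{proposition}\label{transport}
\emph{\texttt{Transport}} is correct. If $y<8$, or if no point of $\cP$ lies on a clear cycle, it has cost $D+yW_y$.
\end{proposition}

\begin{proof}
By \eqref{guide} and Proposition~\ref{disc}, a radius is always found, and
\begin{equation}\label{radius}
r=R\quad\text{or}\quad r(P)<10r .
\end{equation}
The recursion stops when $2\ell\le\rho$, so it has $\poly$ levels. Correctness follows from Proposition~\ref{disc}. Each pivot has cost $y$ and marks at most $R+1$ points. This also pays for the search trees. It therefore suffices to bound the total number of pivots by $(D/y+W_y)\poly$.

Consider a call with $\ell\le R/2$. A pivot that sends points to $\cP'$ has $r<2\ell\le R$, hence $r(P)<20\ell$. By the Lipschitz property,
\begin{equation}\label{child}
\text{all inputs of its two recursive calls have free radius at most }22\ell\le11R.
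\end{equation}
We call \emph{initial} the first call and those whose parent has $\ell>R/2$. There are at most $255$ of them. A pivot is \emph{far} if $r(P)>11R$, and \emph{near} otherwise.

\smallskip\emph{Far pivots.} These occur only in initial calls, and they have $r=R$. If $y<8$, the trivial bound of $D$ pivots per call suffices. Otherwise, fix a call.

For different far pivots, the sets $\{P+j\mid j\in\Z,\ 0\le j\le R/2\}$ are disjoint. If two of them met, the later pivot would already have been marked. So at most $2D/R$ of these sets are free of repetitions.

If there is a repetition, then $P$ lies on a cycle of length at most $R/2$, and all points of that cycle in $\cP$ are marked together. This cycle is not clear. Otherwise, continuing backwards inside its strip would put a point of the original input on a clear cycle. Hence its strip has a boundary line at a depth in $[y/4,8y]$, on which it reaches a puncture $Q$. The cycle is recovered from $Q$ by following a vertical ray to the current depth. There are $2e_Q$ vertical rays at $Q$, so there are at most $2W_y$ such cycles.

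\smallskip\emph{Near pivots.} By \eqref{radius}, a near pivot has $r\ge r(P)/11$. Assign to it a puncture $Q$ on the boundary of its maximal disc, and the angle $\alpha\in\R/2\pi e_Q\Z$ of the ray from $Q$ to $P$. Since $r(P)\le11R<y/4$, this puncture is counted in $W_y$.

Suppose that two near pivots $P$ and $P'$ of one call, chosen in this order, have the same $Q$. Suppose also that their angles differ by at most $1/100$, and that $|r(P')/r(P)-1|\le1/100$. Place both maximal discs in the $w$-plane so that they reach $Q$ at the same point $w^*$. Their centers then differ by an integer $j$, since $P$ and $P'$ lie in the same fiber, and
$$|j|\le r(P)/22\le r/2 .$$
Near $w^*$, both extensions are obtained from the local parameter $(w-w^*)^{1/e_Q}$. Because the angles are close, they use the same determination of it along the ray towards $P'$. So they agree on the intersection of the discs, which is connected and contains both centers. Hence $P'=P+j$, and $P'$ was marked when $P$ was processed. This is a contradiction.

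Since $10\rho\le r(P)\le11R$, each puncture is thus assigned to $O(e_Q\log(y/\rho))$ pivots in any one call. The non-initial calls of a given level have segments of a common length $\ell'$, with starting points spaced at least $\ell'$ apart. By \eqref{child}, $Q$ is assigned in such a call only if its image in $\C/\Z$ is within $44\ell'$ of the starting point. This happens for $O(1)$ calls per level. In total there are $W_y\poly$ near pivots.
\end{proof}

Let $y_*$ be the least $2^j\eta\ge4H$, and let $t_*=e^{-2\pi y_*}$. By Lemma~\ref{punct}, the cycles at depth $y_*$ correspond to the points $\gamma$ of $\bar X$ over $t=0$. They are clear in round $y_*$ and in all later rounds.

\algo{Descent}{A pair $(S,\sigma)$.}{All cycles at depth $y_*$, known.}
\begin{enumerate}
\item Compute the fiber over $w_\eta$ by Lemma~\ref{start}(b). Transport it along $q$ consecutive horizontal segments of length $1/q$. Match the final points with the initial ones to obtain the cycles and their samples.
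\item For $y=\eta,2\eta,\dots,y_*/2$:
\begin{enumerate}
\item Apply \texttt{Annulus} to every cycle. Let $\cP$ consist of the points over $w_y$ of the cycles on which it fails.
\item Transport $\cP$ to $w_{2y}$. Find the cycles and samples of the resulting set as in Step 1.
\item Refine all samples to the accuracy required in the next round.
\end{enumerate}
\end{enumerate}

\begin{proposition}\label{descent}
\emph{\texttt{Descent}} uses $DL\poly$ arithmetic operations, or $D^2L\poly$ bit operations. Afterwards, for a cycle $\gamma$ of length $c$ and any $p\le2^{\theta^3-5}$, the following can be done with $cL\poly$ arithmetic operations, or $c(H+p)L\poly$ bit operations.
\begin{enumerate}
\item[(a)] For all $\psi\in\cF$, decide whether $\psi$ has a pole at $\gamma$. If it does not, approximate $\psi(\gamma)$ within $2^{-p}$ and, when it is known to be real, find its sign.
\item[(b)] List the real branches in $\gamma$, and approximate their values $\psi(t_*)$ within $t_*/4$.
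\end{enumerate}
\end{proposition}

\begin{proof}
The set obtained in Step 2(b) is a union of cycles, because its complement in the fiber is. By Proposition~\ref{annulus}, neither $\cP$ nor its continuations meet a clear cycle. So round $y$ has cost $D+yW_y$. A puncture is counted in $W_y$ for at most six values of $y$, all at most $4y_Q$. Lemma~\ref{punct} therefore gives
$$\sum_y(D+yW_y)\le D\poly .$$
Since $y_*\le D\poly$, both bounds follow.

For (a), apply \texttt{Annulus} to $\gamma$ in rounds $y_*,2y_*,\dots$, up to the first one with $y\ge p$. Substituting $\tilde Z$ gives the Laurent series of $\psi$ within $2B^{-2}\le2^{-y}$ in norm. If $\psi$ has a pole, (H1) shows that the part with negative indices has norm at least $2^{-H-1}$; otherwise that part is zero. In the second case the constant coefficient is $\psi(\gamma)$. By (H1) again, it is zero or has modulus at least $2^{-H-1}$. As $y\ge4H$, these alternatives are distinguished.

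For (b), evaluate the Laurent polynomial of round $y_*$ at the $c$ points over $t_*$ by a Fourier transform. The conjugate of a solution is a solution. So, by Lemma~\ref{newton}(b), a nonreal solution has imaginary part of norm at least $1/(2B)$, and reality is decided. There are no punctures over $(0,t_*]$, so a branch is real if and only if its point over $t_*$ is real.
\end{proof}

The last subroutine compares critical values. Two different values may agree to about $DH$ bits, but few cycles can require that precision.

\algo{LeastValue}{A nonempty set of cycles $\gamma$ over $t=0$, from at most two curves, with $g(\gamma)$ finite and real.}{Those for which $g(\gamma)$ is least.}

\medskip\noindent For $p=1,2,4,\dots$:
\begin{enumerate}
\item Approximate the remaining values within $2^{-p}$. Discard the cycles whose approximation exceeds the least one by more than $2^{1-p}$.
\item Let $\mu$ be the total length of the remaining cycles. If $\mu(p-2)>16DH$, return them.
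\end{enumerate}

\begin{proposition}\label{least}
\emph{\texttt{LeastValue}} is correct and uses $DL\poly$ arithmetic operations, or $D^2L\poly$ bit operations.
\end{proposition}

\begin{proof}
A cycle with least value is never discarded, and the remaining values lie in an interval of length $2^{2-p}$. By (H2), they account for at least $\mu$ roots, with multiplicity, of the product $A$ of the one or two polynomials $A^0_g$. We have $\deg A\le2D$ and $\log\mathsf M(A)\le3H$. If two different values remain, each remaining value has separation at most $2^{2-p}$. Lemma~\ref{sep} then gives $\mu(p-2)\le16DH$. So the returned values are all equal.

There are $O(\log(DH))$ iterations. At the start of each one we have $\mu\le2D$, and $\mu p=O(DH)$ because the previous iteration did not stop. Now apply Proposition~\ref{descent}.
\end{proof}

We can now state the main algorithm.

\algo{Minimize}{The program for $f_1,\dots,f_m,g$, and the integers $l,d,h,b$.}{The approximations of Theorem~\ref{main}.}
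\begin{enumerate}
\item Choose the $a_{ij}$, the $\beta_j$, $\xi$ and $\eta$ at random. Start with an empty list $\mathcal I$.
\item For each $(S,\sigma)\in\cS$:
\begin{enumerate}
\item Run \texttt{Descent}. Keep the cycles $\gamma$ that contain a real branch, on which $x$ has no pole, and with $x(\gamma)\in E$.
\item If any are kept, apply \texttt{LeastValue} to them, together with one member of $\mathcal I$ if $\mathcal I\ne\emptyset$. If that member survives, add the other survivors to $\mathcal I$. Otherwise, replace $\mathcal I$ by the survivors.
\end{enumerate}
\item For $\gamma\in\mathcal I$, approximate $x(\gamma)$ and $g(\gamma)$ within $2^{-b}$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{main}]
The three events we assumed hold together with probability at least $1-2^{-\theta}$. All precisions requested are $O(b+DH)$, within the range of Proposition~\ref{descent}. That proposition makes the tests in Step 2(a) exact.

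Let $C$ be a compact connected component of $E^{\min}$. Since $E^{\min}$ is closed and has finitely many components, $C$ has a compact neighborhood $\mathcal U$ with $\mathcal U\cap E^{\min}=C$. By Proposition~\ref{limit}(a), some kept cycle has its limit in $C$. All kept limits lie in $E$. So the least kept value is $g_{\min}$, and the final list has the required properties. Summing Propositions~\ref{descent} and~\ref{least} over $\cS$ gives both complexity bounds.

For the exact description, fix $\gamma\in\mathcal I$, of length $c$, and let $\psi$ be $g$ or a coordinate of $x$. Compute to $O(H\log(2D))$ bits the values of $\psi$ at all cycles of the same curve where it has no pole. Multiply out the product in (H2) with a balanced tree. All partial products have norm at most $2^D\mathsf M(A^0_\psi)\le2^{2H}$, so this precision gives the coefficients within $2^{-2H-2}$. They are rationals with a common denominator at most $2^H$, and continued fractions recover them.

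The root $\psi(\gamma)$ has multiplicity at least $c$. By Lemma~\ref{sep}, its separation is at least $2^{-16DH/c}$. Refining $\gamma$ to $\lceil16DH/c\rceil+3$ bits thus gives an isolating interval. These steps take $D^2L\poly$ bit operations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}]
(a) Take $g=\sum x_j^2$, omit Step 2(b), and approximate all kept limits. On each connected component of $E$, the minimizers of $g$ form a nonempty compact set. It has a compact neighborhood that misses the other components. By Proposition~\ref{limit}(a), the kept limits meet every component. They all lie in $E$, so there are none exactly when $E$ is empty.

(b) Add $f_{m+1}=1$, and run \texttt{Descent} for all $S$ with $\sigma=(-1,\dots,-1)$. Keep a real branch if the approximations of all the $f_i$ at $t_*$, given by Proposition~\ref{descent}(b), exceed $t_*/2$. By (H3) for $f_i$, a kept branch stays in $\mathcal O$ for $0<t\le t_*$. By (H3) for $f_i-t$, the branch of Proposition~\ref{limit}(b) is kept. Thus $\mathcal O$ is empty exactly when no branch is kept. Otherwise, the infimum is the least limit of $g$ along a kept branch.

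If $g$ has a pole on a kept branch, (H3) for $g\pm1$ shows that its value at $t_*$ is greater than $1$ or less than $-1$, according as the limit is $+\infty$ or $-\infty$. So infinite limits are recognized. Finite ones are compared by \texttt{LeastValue}, as in Step 2(b).

Finally, let $m=0$. By Proposition~\ref{limit}(b) and the continuity of $g$, a finite infimum is attained if and only if $x$ has no pole on some kept cycle $\gamma$ of least value. In that case $x(\gamma)$ is a minimizer. The complexity is estimated as before.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BPR06} S.~Basu, R.~Pollack, M.-F.~Roy, \emph{Algorithms in Real Algebraic Geometry}, 2nd ed., Springer, 2006.
\bibitem{BGS26} J.~Berthomieu, E.~Gillot, M.~Safey El Din, Computing points in connected components defined by a real inequation: algorithms, complexity and implementations, Part I, arXiv:2605.18110.
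\bibitem{Bre76} R.~P.~Brent, Multiple-precision zero-finding methods and the complexity of elementary function evaluation, in \emph{Analytic Computational Complexity}, Academic Press, 1976.
\bibitem{BC11} P.~B\"urgisser, F.~Cucker, On a problem posed by Steve Smale, \emph{Ann. of Math.} 174 (2011).
\bibitem{CHW26} E.~R.~Cobian, J.~D.~Hauenstein, C.~W.~Wampler, Spiral endgames for computing singular endpoints of homotopy paths, arXiv:2609.26370.
\bibitem{Con78} J.~B.~Conway, \emph{Functions of One Complex Variable}, 2nd ed., Springer, 1978.
\bibitem{EGS23} J.~Elliott, M.~Giesbrecht, \'E.~Schost, Bit complexity for computing one point in each connected component of a smooth real algebraic set, \emph{J. Symbolic Comput.} 116 (2023).
\bibitem{EMT10} I.~Emiris, B.~Mourrain, E.~Tsigaridas, The DMM bound: multivariate (aggregate) separation bounds, \emph{Proc. ISSAC} 2010.
\bibitem{GG13} J.~von zur Gathen, J.~Gerhard, \emph{Modern Computer Algebra}, 3rd ed., Cambridge University Press, 2013.
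\bibitem{GLS01} M.~Giusti, G.~Lecerf, B.~Salvy, A Gr\"obner free alternative for polynomial system solving, \emph{J. Complexity} 17 (2001).
\bibitem{GS11} A.~Greuet, M.~Safey El Din, Deciding reachability of the infimum of a multivariate polynomial, \emph{Proc. ISSAC} 2011.
\bibitem{GS14} A.~Greuet, M.~Safey El Din, Probabilistic algorithm for polynomial optimization over a real algebraic set, \emph{SIAM J. Optim.} 24 (2014).
\bibitem{vdH99} J.~van der Hoeven, Fast evaluation of holonomic functions, \emph{Theoret. Comput. Sci.} 210 (1999).
\bibitem{HL21} J.~van der Hoeven, G.~Lecerf, On the complexity exponent of polynomial system solving, \emph{Found. Comput. Math.} 21 (2021).
\bibitem{JP14} G.~Jeronimo, D.~Perrucci, A probabilistic symbolic algorithm to find the minimum of a polynomial function on a basic closed semialgebraic set, \emph{Discrete Comput. Geom.} 52 (2014).
\bibitem{JPS10} G.~Jeronimo, D.~Perrucci, J.~Sabia, On sign conditions over real multivariate polynomials, \emph{Discrete Comput. Geom.} 44 (2010).
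\bibitem{JPT13} G.~Jeronimo, D.~Perrucci, E.~Tsigaridas, On the minimum of a polynomial function on a basic closed semialgebraic set and applications, \emph{SIAM J. Optim.} 23 (2013).
\bibitem{KKZ26} M.~Karapetyants, V.~Kolmogorov, J.~Zapata, A superlinear arclength endgame for corank-one singular polynomial systems, arXiv:2607.06329.
\bibitem{KS15} A.~Kobel, M.~Sagraloff, On the complexity of computing with planar algebraic curves, \emph{J. Complexity} 31 (2015).
\bibitem{MSW91} A.~P.~Morgan, A.~J.~Sommese, C.~W.~Wampler, Computing singular solutions to nonlinear analytic systems, \emph{Numer. Math.} 58 (1991).
\bibitem{NR09} J.~Nie, K.~Ranestad, Algebraic degree of polynomial optimization, \emph{SIAM J. Optim.} 20 (2009).
\bibitem{Saf08} M.~Safey El Din, Computing the global optima of a multivariate polynomial over the reals, \emph{Proc. ISSAC} 2008.
\bibitem{SS18} M.~Safey El Din, \'E.~Schost, Bit complexity for multi-homogeneous polynomial system solving: application to polynomial minimization, \emph{J. Symbolic Comput.} 87 (2018).
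\bibitem{Som04} M.~Sombra, The height of the mixed sparse resultant, \emph{Amer. J. Math.} 126 (2004); arXiv:math/0211449.
\end{thebibliography}

\end{document}
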